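\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\newcommand{\ep}{\varepsilon}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\bb}{{\bf b}}
\newcommand{\nn}{{\bf n}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\IIo}{\overset{\circ}{II}}
\newcommand{\Ao}{\overset{\circ}{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Approximation by closed Willmore surfaces]{Approximation of surfaces in conformal 3-sphere by closed Willmore surfaces}
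\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Runge theorem for the Willmore equation: every compact piece of a Willmore surface in the 3-sphere, of any topology, is a smooth limit of pieces of closed immersed Willmore surfaces. More generally, every closed immersed surface becomes $C^2$-close to a domain in a closed Willmore surface once discs of arbitrarily small total area are removed. The proof rests on the fact that a catenoidal neck between two tangent Willmore surfaces behaves like a contact between elastic bodies, which can push but cannot pull. We use such contacts to hold an arbitrary surface in place by round spheres and Clifford tori.
\end{abstract}
\maketitle

\section{Introduction}

By the classical theorem of Runge, a function holomorphic near a compact subset of the plane is a limit of rational functions. Thus solutions of the Cauchy--Riemann equation on a closed surface account for all local solutions. In the conformal geometry of a surface $\hat x$ in $\Sp^3$, which goes back to Blaschke \cite{blaschke}, the basic equation is the Willmore equation
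$$
\HH=\Delta H+|\IIo|^2H=0 .
$$
Qing, Wang and Zhong \cite{QWZ} construct local scalar conformal invariants of $\hat x$ from an associate 4-surface in Minkowski spacetime, with a view to the differential equations that such invariants define. The first of their invariants to involve derivatives of the curvature is $\HH$, and the associate surface is minimal exactly when $\HH=0$.

Local Willmore surfaces are plentiful, as the solution of the Bj\"orling problem by Brander and Wang \cite{BW} shows. Closed ones are much harder to find. The spheres were classified by Bryant \cite{bryant}. Other examples come from minimal surfaces \cite{lawson}, from symmetry and integrable systems \cite{pinkall, BB}, and from minimizing the energy in a given genus \cite{simon, BK, MN}. The scarcity of examples of higher genus is discussed in \cite{HP}. One may therefore ask which local solutions can be seen on closed surfaces. In this paper we show that, up to arbitrarily small errors, all of them can. Throughout, a closed Willmore surface is a smooth immersion, without branch points, of a compact surface without boundary on which $\HH=0$.

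\begin{theorem}\label{runge}
Suppose that $\hat x:\textup{N}^2\to\Sp^3$ is a Willmore immersion of a surface with no closed component, and that $K\subset\textup{N}^2$ is compact. Then there are closed connected Willmore surfaces $\hat x_j:\textup{M}_j^2\to\Sp^3$, and embeddings $\iota_j$ of a neighborhood of $K$ into $\textup{M}^2_j$, such that $\hat x_j\circ\iota_j\to\hat x$ in $C^\infty$. If $\textup{N}^2$ is orientable, then the $\textup{M}^2_j$ may be taken orientable.
\end{theorem}

Nothing is assumed about the topology, the umbilical points or the stability of $\hat x$. We deduce Theorem \ref{runge} from a stronger result, in which the given surface need not be Willmore at all.

\begin{theorem}\label{main}
Suppose that $\hat x:\Sigma\to\Sp^3$ is any smooth immersion of a closed connected surface, and that $\HH=0$ near a compact set $K\subset\Sigma$, possibly empty. Let $\delta>0$ and $l\in\mathbb N$. Then one can remove from $\Sigma\setminus K$ finitely many disjoint discs, each of diameter less than $\delta$ and together of area less than $\delta$, so that the remaining surface $\Sigma'$ is a domain in a closed connected Willmore surface $\hat x':\textup{M}^2\to\Sp^3$ with
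$$
\|\hat x'-\hat x\|_{C^2(\Sigma')}+\|\hat x'-\hat x\|_{C^l(K)}<\delta .
$$
\end{theorem}

The proof has three parts. In Section \ref{necks} we join two nearly tangent sheets by a Willmore annulus close to a M\"obius image of a tiny catenoid. The annulus acts on the sheets as a pair of opposite point forces, in the direction dictated by the difference of the mean curvatures (cf. Proposition \ref{contact}). To choose the M\"obius transformation we invert the difference of the traceless second fundamental forms, much as $\IIo$ is inverted in \cite{QWZ} to find the conformal transform. In Section \ref{cages} we show that any round sphere or Clifford torus can be held in place by such one-sided contacts with finitely many others, the last of which are fixed by symmetry (cf. Proposition \ref{held}). In Section \ref{closed} we press about $\ep^{-2}$ held tori against $\Sigma$ from both sides and find an equilibrium by degree theory. Each contact carries only a small part of the load $\HH$, and so it can be realized by a neck.

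The closest predecessors in spirit are the Runge theorems of Donaldson \cite{donaldson} for instantons and of Gournay \cite{gournay} for pseudo-holomorphic maps. There too one extends the local solution arbitrarily and grafts many bubbles where the equation fails. Catenoidal necks at points of tangency were used for constant mean curvature surfaces by Mazzeo, Pacard and Pollack \cite{MPP}. Degenerating Willmore necks and their residues have been analyzed by Laurain and Rivi\`ere \cite{LR}, Martino \cite{martino}, and Li, Yin and Zhou \cite{LYZ}. Our force law agrees with Martino's description of the conformal Gauss map on a neck as a light-like geodesic. Rigidity under one-sided constraints is familiar from tensegrity frameworks \cite{RW}.

We remark that our surfaces are immersed rather than embedded, and that we have no bound on their genus or energy. The construction uses the symmetries of $\Sp^3$, so it does not treat general conformal 3-manifolds.

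\section{Necks between tangent surfaces}\label{necks}

In this section we construct the necks and compute the force they exert. For a unit normal $\nn$ we put $II=-\langle d\hat x,d\nn\rangle$ and $H=\frac12\tr II$. Then $\HH\nn$ is the $L^2$ gradient of $W=\int(H^2+1)\,dA$ in $\Sp^3$, and of $\int H^2dA$ in $\R^3$. Under stereographic projections and M\"obius transformations, $\HH$ is multiplied by $\lambda^{-3}$, where $\lambda$ is the conformal factor (cf. \cite{QWZ}).

The letter $\ep$ denotes a small parameter, and
$$
\kappa=\ep^{1/20}.
$$
Constants $c,C>0$ are independent of $\ep$, and $o(1)$ tends to zero with $\ep$, uniformly in all other data. We fix a H\"older exponent $\alpha\in(0,1)$.

\subsection{Graphs and their M\"obius transforms}

For the graph of a function $f$ in $\R^3$, with upward normal, the variational structure gives
\begin{equation}\label{graph}
\HH[f]=\tfrac12\Delta^2f+\partial_i\partial_jP^{ij}+\partial_iP^i ,
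\end{equation}
where $P^{ij}$ and $P^i$ are smooth odd functions of $(\nabla f,\nabla^2f)$ with no linear part. Let $D$ be the closed unit disc and put
$$
\bb f=(f,\Delta f)|_{\partial D}\in\mathcal B=C^{4,\alpha}(\Sp^1)\times C^{2,\alpha}(\Sp^1).
$$
By the inverse function theorem, the map
\begin{equation}\label{navier}
C^{4,\alpha}(D)\to C^{0,\alpha}(D)\times\mathcal B,\qquad f\mapsto(\HH[f],\bb f),
\end{equation}
is a diffeomorphism near $0$.

A pair $(A_+,A_-)$ of symmetric $2\times2$ matrices is \emph{admissible} if $A=A_+-A_-$ satisfies
$$
\tr A>0,\qquad \det A\ne0,\qquad \Ao\neq0 .
$$
Note that the traceless part $\Ao$ is then invertible. We let $(A_+,A_-)$ range over a compact set of admissible pairs and put $q_\pm(x)=\frac12\langle A_\pm x,x\rangle$. The data for a neck are two functions $f_\pm$ and a number $L$ with
\begin{equation}\label{data}
\|f_\pm-\ep q_\pm\|_{C^6(2D)}\le C\kappa\ep,\qquad L\ge c/\ep .
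\end{equation}

We need eight parameters $\Lambda=(c_+,c_-,p,\omega,k)\in\R\times\R\times(\R^2)^3$. Let $\Psi_\pm$ be the translation by $-(p,\ep c_\pm)$, followed by the rotation generated by $(x,z)\mapsto\ep(z\omega,-\langle\omega,x\rangle)$, followed by the special conformal transformation generated by $X\mapsto|X|^2k-2\langle k,X\rangle X$, with $k$ horizontal. For small $\Lambda$, the image under $\Psi_\pm$ of the graph of $f_\pm$ contains the graph of a function $f^\Lambda_\pm$ on $D$.

In the coordinates $(x,z/\ep)$ the maps $\Psi_\pm$ are smooth in $(\Lambda,\ep)$ up to $\ep=0$. Hence $\Lambda\mapsto f_\pm^\Lambda/\ep\in C^{4,\alpha}(D)$ is $C^1$, and its derivative has a uniform modulus of continuity. Up to $o(1)$, the derivative at $0$ is
\begin{equation}\label{variation}
\Lambda\mapsto-c_\pm+\langle A_\pm p-\omega,x\rangle+2\langle k,x\rangle q_\pm-|x|^2\langle A_\pm k,x\rangle .
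\end{equation}
This polynomial is biharmonic, and its Laplacian is $-4\langle\Ao_\pm k,x\rangle$.

For $\beta=(\beta_+,\beta_-)\in\mathcal B^2$ let $y_\pm$ be the biharmonic functions on $D$ with $\bb y_\pm=\beta_\pm$, and set
$$
\DD\beta=\big(y_+(0),\,y_-(0),\,\nabla y_+(0),\,\nabla y_-(0),\,\nabla\Delta(y_+-y_-)(0)\big)\in\R^8 .
$$
We write $\bb q$ for $(\bb q_+,\bb q_-)$, and likewise for other pairs. Then $\DD\bb q=0$, while $\DD\bb$ applied to \eqref{variation} gives
\begin{equation}\label{eight}
\Lambda\mapsto(-c_+,\,-c_-,\,A_+p-\omega,\,A_-p-\omega,\,-4\Ao k).
\end{equation}
By admissibility this is an isomorphism of $\R^8$.

\subsection{Willmore annuli near the catenoid}

Let $a=1/\cosh L$ and $r=a\cosh t$. The catenoid $X=(re^{i\theta},at)$, $|t|\le L$, has unit normal $N=(-\sech t\,e^{i\theta},\tanh t)$ and Jacobi operator
$$
J=r^{-2}(\partial_t^2+\partial_\theta^2+2\sech^2t).
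$$
Since $H=0$, the linearization of $\HH$ is $\frac12J^2$. We use the norms
$$
\|\phi\|=\sup r^{-2}|\phi|_{4,\alpha},\qquad \|g\|_*=\sup\,(1+ar^{-2})^{-1}|g|_{0,\alpha},
$$
where the H\"older norms are taken in $(t,\theta)$ on bands of unit length. Let $\bb_L\phi\in\mathcal B^2$ have the components $\pm(\phi,J\phi)|_{t=\pm L}$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{linear}
There is a linear operator $\GG$ such that $\phi=\GG(g,\beta)$ solves $J^2\phi=g$ and has the following properties.
\begin{enumerate}
\item $\|\phi\|\le C(\|g\|_*+\|\beta\|)$ and $|\DD\bb_L\phi|\le C\|g\|_*+o(1)\|\beta\|$.
\item If $\DD\bb_L\phi=\DD\beta$, then $\bb_L\phi=\beta$.
\item For $\pm t>0$, the mean $\bar\psi(t)$ of $J\phi$ over $\theta$ satisfies
$$
\bar\psi'(t)=\pm\gamma/L+O\big((r+a/r)(\|g\|_*+\|\beta\|)\big),
$$
where $\gamma=\frac12\Delta(y_+-y_-)(0)+O(\|g\|_*)+o(1)\|\beta\|$.
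\end{enumerate}
\end{lemma}

Fix a vector field $V$ along the catenoid, independent of $a$, with $\langle V,N\rangle=1$ and with $V=(0,0,\coth t)$ for $|t|\ge2$. The parts $\pm t\geq2$ of $X+\phi V$ are the graphs of
$$
v_\pm=\pm(a|t|+\phi\,|\coth t|).
$$
Write $\HH(X+\phi V)=\frac12J^2\phi+\mathcal N(\phi)$. For small $\|\phi_1\|$ and $\|\phi_2\|$ we claim that
\begin{equation}\label{quadratic}
\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_*\le C(\|\phi_1\|+\|\phi_2\|)\|\phi_1-\phi_2\| .
\end{equation}
Indeed, by scaling, $r^3\HH$ is a uniformly smooth function of the 4-jet of $\phi/r$, and this jet is $O(r\|\phi\|)$. The second derivative of this function is $O(a/r+r)$. For $|t|\le2$ this only says that it is bounded. For $|t|\ge2$ it holds because \eqref{graph} is odd and involves only the quantities $r^{j-1}\nabla^jv_\pm=O(a/r+r)$ with $j\ge1$. Since $r^{-3}(a/r+r)r^2=1+ar^{-2}$, the claim follows.

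\begin{proposition}\label{annulus}
Suppose that \eqref{data} holds and that $\ep$ is small. Then there are $\Lambda=o(1)$ and $\phi$ with $\|\phi\|\le C\ep$, depending continuously on $(f_\pm,L)$, such that $X+\phi V$ is an immersed Willmore annulus and $\bb v_\pm=\bb f^\Lambda_\pm$. Moreover $\phi=\GG(g,\beta)$ with $\|g\|_*\le C\ep^2$ and $\beta=\ep(\bb q+o(1))$.
\end{proposition}

\begin{proof}
Since $r\partial_r=\coth t\,\partial_t$, the difference $\bb v-\bb_L\phi$ is affine in $\phi$, with constant term $O(aL)=o(\ep)$ and linear part of norm $O(a^2)$. Put
$$
g=-2\mathcal N(\phi),\qquad\beta=\bb f^\Lambda-(\bb v-\bb_L\phi).
$$
By Lemma \ref{linear}(2) it suffices to solve $\phi=\GG(g,\beta)$ and $\DD\beta=\DD\bb_L\GG(g,\beta)$. Take $(\phi/\ep,\Lambda)$ as the unknown. By \eqref{quadratic} and Lemma \ref{linear}(1), the system differs from
$$
\phi/\ep-\GG(0,\bb f^\Lambda/\ep)=0,\qquad\DD\bb f^\Lambda/\ep=0
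$$
by terms whose size and Lipschitz constant are $o(1)$ when $\phi/\ep$ is bounded and $\Lambda$ is small. The point $(\GG(0,\bb q),0)$ solves the latter system up to $o(1)$. The derivative there is triangular, and by \eqref{eight} it has a uniformly bounded inverse. The contraction principle gives a unique solution in a small fixed ball about this point, and the solution lies at distance $o(1)$ from it. It is continuous in the data, once the cylinders for different $L$ are identified by rescaling $t$.
\end{proof}

\subsection{The force of a neck}

Using \eqref{navier}, let $w_\pm$ be the small solution of $\HH[w_\pm]=0$ on $D$ with $\bb w_\pm=\bb v_\pm$. Fix a smooth radial function $\zeta$ that vanishes for $|x|\le\frac14$ and equals $1$ for $|x|\ge\frac12$. Define
\begin{equation}\label{mu}
z_\pm=w_\pm+\zeta(v_\pm-w_\pm),\qquad G_\pm=\HH[z_\pm],\qquad\mu=\frac{\pi\tr A}{2L}.
\end{equation}

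\begin{lemma}\label{force}
The functions $G_\pm$ are supported in $\{\frac14\le|x|\le\frac12\}$, and
$$
\|G_\pm\|_{C^3}\le C\ep\mu,\qquad\int_DG_\pm\,dx=\pm\ep\mu(1+o(1)).
$$
\end{lemma}

\begin{proof}
The statement about the support is clear. Let $\rho=a^{1/3}$ and $\tilde v_\pm=\zeta(x/\rho)v_\pm$. Since $aL\le\ep\rho^2$, we have $|\nabla^j\tilde v_\pm|\le C\ep r^{2-j}$ for $j\le4$. So $\tilde G_\pm=\HH[\tilde v_\pm]$ is supported in $\{r\le\rho\}$ and has $L^1$ norm $O(\ep)$. The nonlinear terms in \eqref{graph} are $O(\ep^3)$ pointwise. Hence, by Lemma \ref{linear}(3),
$$
\int_D\tilde G_\pm\,dx=\frac12\int_{r=\rho}\partial_r\Delta v_\pm\,ds+O(\ep\rho)=\pm\frac{\pi\gamma}L+O(\ep\rho).
$$
This equals $\pm\ep\mu(1+o(1))$, because $\gamma=\frac\ep2(\tr A+o(1))$ and $\rho L=o(1)$. The operator \eqref{graph} is a divergence and $z_\pm=\tilde v_\pm$ near $\partial D$, so $G_\pm$ has the same integral.

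Now drop the signs and put $y=\tilde v-w$, so that $\bb y=0$. For $r\ge\frac1{16}$, $y$ is the difference of two small solutions of $\HH=0$. Schauder estimates therefore bound its $C^{4,\alpha}$ norm on $\{\frac18\le r\le1\}$, and its $C^7$ norm on $\{\frac14\le r\le\frac12\}$, by $C\|y\|_{H^2(D)}$.

Multiply $\HH[\tilde v]-\HH[w]=\tilde G$ by $y$ and integrate by parts. The leading term gives $\frac12\int(\Delta y)^2\ge c\|y\|^2_{H^2}$. Both $\tilde v$ and $w$ are $O(\ep)$ in $C^2$, so the differences of the $P$'s are at most $C\ep^2(|\nabla y|+|\nabla^2y|)$. They contribute $O(\ep^2)\|y\|_{H^2}^2$, the boundary term being covered by the Schauder estimate. As $H^2\subset C^{0,1/2}$, we obtain
$$
c\|y\|_{H^2}^2\le\int_D\tilde Gy\,dx\le C(\ep\mu+\ep\rho^{1/2})\|y\|_{H^2}.
$$
Thus $\|y\|_{H^2}\le C\ep\mu$, and the bound on $G=\HH[w+\zeta y]-\HH[w]$ follows.
\end{proof}

\subsection{Contacts in the 3-sphere}

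Let $S$ be a closed surface immersed in $\Sp^3$, not necessarily connected. For a small normal field $u$ let $S_u$ be the immersion $\exp u$, and let $\WW(u)$ be the gradient of $u\mapsto W(S_u)$ in $L^2(S)$. Locally we regard normal fields as functions. Then $\WW(u)$ is $\HH(S_u)$ times a positive function of the 1-jet of $u$, which equals $1$ at $u=0$. We will only consider fields with
\begin{equation}\label{small}
|u|\le\ep,\qquad|\nabla^ju|\le\kappa\ep^{2-j}\quad(1\le j\le6).
\end{equation}

\begin{definition}
A contact $e$ is a pair of distinct points $e_+,e_-\in S$ with the same image and a common unit normal $\nn$, such that $(II(e_+),II(e_-))$ is admissible. We say that the sheet through $e_+$ presses the other sheet from the side $\nn$. The gap of a normal field $u$ at $e$ is
$$
\ell_eu=\langle u(e_+),\nn\rangle-\langle u(e_-),\nn\rangle .
$$
\end{definition}

Reversing $\nn$ exchanges $e_+$ and $e_-$ and leaves $\ell_e$ unchanged; we regard the result as the same contact. M\"obius transformations preserve contacts and their sides. An \emph{approximate contact} is obtained from a contact by moving one sheet, together with its normal, by an isometry within $\ep^3$ of the identity.

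\begin{proposition}\label{contact}
Suppose that $e$ is an approximate contact and that $\ep$ is small. Then to each $u$ satisfying \eqref{small} and each $\mu\in(0,\ep]$ one can assign a number $d_e$ and a normal field $F_e\in C^{2,\alpha}(S)$, continuously in $(u,\mu)\in C^6\times(0,\ep]$, so that the following hold.
\begin{enumerate}
\item $d_e=\ell_eu+O(\ep^2)$.
\item $F_e$ is supported in the $\ep$-discs about $e_\pm$, and $|\nabla^jF_e|\le C\mu\ep^{-2-j}$ for $j\le3$. Its integral over the disc about $e_\pm$ is $\pm\mu(1+o(1))$.
\item If $d_e=0$ and $\WW(u)=F_e$ on the $2\ep$-discs about $e_\pm$, then one can remove from $S_u$ a disc inside each $\ep$-disc and insert an annulus, so that the resulting surface is a Willmore immersion there.
\end{enumerate}
The constants are uniform when the underlying contact ranges over a compact family.
\end{proposition}

\begin{proof}
Take the stereographic chart that is centered at the point of contact and isometric there, with $\nn$ vertical. Magnify it by $1/\ep$. By \eqref{small} and Taylor's formula, the two sheets of $S_u$ over $2D$ are the graphs of $f_\pm+u(e_\pm)/\ep$, where $f_\pm$ satisfy \eqref{data} with $A_\pm=II(e_\pm)$. Define $L$ by \eqref{mu}, apply Proposition \ref{annulus}, and put
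$$
d_e=\ell_eu+\ep^2(c_+-c_-).
$$
The graph of $f^\Lambda_\pm$ is a conformal image of a disc in $S_u$, with conformal factor $\ep^{-1}(1+o(1))$. On this disc $\WW(u)=\ep^{-3}m\,\HH[f^\Lambda_\pm]$, where $m=1+o(1)$ is bounded in $C^3$ in the magnified chart. Define $F_e=\ep^{-3}m\,G_\pm$ there and $F_e=0$ elsewhere. Then (1) is clear, and (2) follows from Lemma \ref{force}.

If $\WW(u)=F_e$, then $f^\Lambda_\pm$ and $z_\pm$ have the same image under \eqref{navier}. So they coincide, and $f^\Lambda_\pm=v_\pm$ for $\frac12\le|x|\le1$. If also $d_e=0$, then both sheets have been moved by the same M\"obius transformation. We replace the two discs $|x|<\frac12$ by the corresponding part of $X+\phi V$ and transform back.
\end{proof}

\section{Cages of spheres and Clifford tori}\label{cages}

In this section we build the supports that will carry the forces. The constructions here are finite dimensional and do not involve $\ep$.

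\subsection{Bodies}

A \emph{body} is a round 2-sphere or a M\"obius image of the Clifford torus; we call the latter simply a torus. Bodies are Willmore surfaces, and tori have no umbilical point.

The linearization of $\HH$ is $\frac12\Delta(\Delta+2)$ on a great sphere. On the minimal Clifford torus it is $\frac12(\Delta+2)(\Delta+4)$, and there $-\Delta$ has the eigenvalues $0,2,4,8,\dots$. By conformal invariance, the second variation $Q_B$ of $W$ at any body $B$ is therefore nonnegative, and its kernel consists of the normal components of conformal vector fields (cf. Weiner \cite{weiner}). We call these the \emph{Jacobi fields} of $B$. They are real analytic, and $Q_B$ controls the squared $H^2$ norm modulo Jacobi fields.

\subsection{Anchors}

Regard $\Sp^3\subset\mathbb C^2$. Let $\mathbb G\subset O(4)$ be generated by the diagonal torus $\mathbb T^2$ and the two maps $(z_1,z_2)\mapsto(\bar z_1,z_2)$ and $(z_1,z_2)\mapsto(z_2,z_1)$. It is the semidirect product of $\mathbb T^2$ with a group of order 8. Hence finitely many of its elements can always be perturbed, arbitrarily little, into a common finite subgroup: one makes their $\mathbb T^2$-components of finite order.

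Take stereographic coordinates $(X,Y,Z)$ centered at $(1,1)/\sqrt2$, with the $X$- and $Y$-axes tangent to the curves $(e^{i\theta},e^{i\theta})/\sqrt2$ and $(e^{-i\theta},e^{i\theta})/\sqrt2$. The two maps above become $(X,Y,Z)\mapsto(Y,X,Z)$ and $(X,Y,Z)\mapsto(X,-Y,-Z)$. So $\mathbb G$ contains the group $\Gamma_0$, of order 4, generated by the half-turns about the coordinate axes. If the chart is magnified by $1/s$ and $s\to0$, the action of $\mathbb T^2$ near the identity converges smoothly to the action of the translations in $X$ and $Y$.

Let $T$ be the torus of revolution
$$
\big((\sqrt2+p)\cos\theta,\ q,\ (\sqrt2+p)\sin\theta\big),\qquad p^2+q^2=1 .
$$
It is a body, invariant under $\Gamma_0$. The group $\Gamma_0$ preserves the function $p$ and acts freely where $p\ne\pm1$. The outward normal is $\nn=(p\cos\theta,q,p\sin\theta)$. The principal curvatures with respect to $-\nn$ are $1$ along the meridians and
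$$
k(p)=p/(\sqrt2+p)
$$
along the parallels. The only $\Gamma_0$-invariant conformal vector fields are the multiples of the dilation field. So, by averaging, the $\Gamma_0$-invariant Jacobi fields of $T$ are the multiples of
$$
\sigma=1+\sqrt2\,p .
$$
The next lemma locks this last degree of freedom.

\begin{lemma}\label{lock}
For small $s>0$ there are $g_1,g_2\in\mathbb G$, and contacts $e_i$ between a point $x_i$ of $sT$ and a point $g_ix_i'$ of $g_i(sT)$, all continuous in $s$, with the following properties.
\begin{enumerate}
\item The values of $p$ at $x_1,x_1',x_2,x_2'$ are distinct and stay away from $\pm1$ and $\pm\frac12$.
\item Let $u$ be a $\Gamma_0$-invariant Jacobi field of $sT$, carried to $g_i(sT)$ by $g_i$. If $\ell_{e_1}u\ge0$ and $\ell_{e_2}u\ge0$, then $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work in the limit $s=0$. Let $T'$ be the image of $T$ under the exchange of $X$ and $Y$, and let $p^2+p'^2=1$. The outward normals of $T$ at $(\sqrt2+p,-p',0)$ and of $T'$ at $(-p,\sqrt2+p',0)$ are opposite. Translate $T'$ in $X$ and $Y$ so that these points coincide. Both meridians lie in the plane $Z=0$. Hence, with respect to the outward normal of $T$,
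$$
II_{T'}-II_T=\diag\big(2,\ k(p)+k(p')\big).
$$
At $(p,p')=(0,1)$ this is $\diag(2,\sqrt2-1)$, and at $(0,-1)$ it is $\diag(2,-\sqrt2-1)$. Both give contacts, and the traces have opposite signs. The gap of $\sigma$ is therefore $-(\sigma(p)+\sigma(p'))=-2-\sqrt2$ in the first case and $\sigma(p)+\sigma(p')=2-\sqrt2$ in the second. These have opposite signs, which gives (2). Moving the two pairs $(p,p')$ slightly along the circle gives (1) as well.

At each contact the difference of the heights of the two sheets has a nondegenerate critical point. The critical value changes at a nonzero rate when $T'$ is translated along the common normal, which lies in the $XY$-plane. By the implicit function theorem both contacts persist for small $s$.
\end{proof}

An \emph{anchor} is a torus $\tau(sT)$, with $\tau\in\mathbb T^2$ and $s$ small. It comes with the symmetry group $\tau\Gamma_0\tau^{-1}$ and the two contacts $\tau e_1,\tau e_2$. Normal fields on an anchor are always assumed to be invariant under its symmetry group, and the gaps at these two contacts are understood as in Lemma \ref{lock}.

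\begin{lemma}\label{first}
There is a round sphere $B_0$ and a nonempty open subset of it at each point of which $B_0$ is pressed from either side by an anchor. The contact points on these anchors have $p$ close to $\pm\frac12$. The two anchors exist, and vary continuously, for all nearby points and tangent planes in $\Sp^3$.
\end{lemma}

\begin{proof}
Again we begin in the limit, where the anchors are the translates in $X$ and $Y$ of the tori $sT$, $s>0$. Let $B_0$ be the plane through $(0,0,1)$ with normal $\nu=(0,\frac{\sqrt3}2,\frac12)$. The point of $sT$ with $\theta=\frac\pi2$ and $(p,q)=\pm(\frac12,\frac{\sqrt3}2)$ has normal $\pm\nu$, and it has $Z=1$ when $1/s=\sqrt2\pm\frac12$. So two anchors are tangent to $B_0$ at $(0,0,1)$. Their second fundamental forms with respect to $-\nu$ are $\diag(\frac12\pm\sqrt2,\frac12)$. These are invertible and not umbilical, and the traces $1\pm\sqrt2$ have opposite signs.

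Near either solution, the normal determines $(p,q,\theta)$ smoothly, because $p\neq0$. The coordinate $Z$ then determines $s$, and the coordinates $X,Y$ determine the translation. Thus the map from pointed anchors to pointed tangent planes is a local diffeomorphism. All of this persists when the magnification is large but finite.
\end{proof}

\subsection{Cages}

\begin{definition}
Cages and their roots are defined recursively. An anchor with its two contacts is a cage, whose root is the anchor. Next let $B$ be a body with distinct points $x_1,\dots,x_m$ and unit normals $\nn_i$ at $x_i$. Assume that
\begin{equation}\label{span}
\text{no nonzero Jacobi field of $B$ has $\langle u(x_i),\nn_i\rangle\le0$ for all $i$.}
\end{equation}
Assume that $B$ is pressed at each $x_i$, from the side $\nn_i$, by the root of a cage, at a point of that root which is not yet a contact point. If that root is an anchor, we require the contact to be one of those in Lemma \ref{first}. Then the disjoint union of $B$ and these $m$ cages, with all the contacts, is a cage with root $B$.

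A body is held if it is the root of two cages of the second kind whose sets of contact points on it are disjoint.
\end{definition}

A held body is thus the root of a cage avoiding any prescribed point of it. A cage of the second kind can be deformed along with its root: apply a M\"obius transformation near the identity to all bodies other than the anchors, and choose the anchors again by Lemma \ref{first}. In particular, being held is an open condition.

\begin{proposition}\label{held}
Every body is held.
\end{proposition}

\begin{proof}
We start with a criterion. Suppose that, at each point of a nonempty open set $O\subset B$, the body $B$ is pressed from either side by a held body or by an anchor from Lemma \ref{first}. By analyticity, a Jacobi field is determined by its values at finitely many points of $O$. Taking each of these points twice, with opposite normals, we get \eqref{span}. This condition is open, so we may move the points apart, and we may do so in two disjoint ways. Hence $B$ is held. In particular $B_0$ is held.

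Now let $B$ be a torus and $P$ its mean curvature sphere at a point $y$. We claim that $B$ is held if and only if $P$ is. The difference of their second fundamental forms at $y$ is traceless and nonzero, hence invertible. So every nearby tangency between a torus and a sphere with different mean curvatures is a contact.

Suppose that $P$ is held. For $x\in B$ near $y$, consider the spheres tangent to $B$ at $x$ whose mean curvature is slightly larger or smaller than $H(x)$. They are close to $P$, hence held, and they press $B$ from both sides. So $B$ is held.

Suppose that $B$ is held. Let $x\in P$ be near $y$, and let $P'$ be a sphere tangent to $P$ at $x$ with slightly larger or smaller mean curvature. A M\"obius transformation near the identity takes $(P,y)$ to $(P',x)$. It takes $B$ to a held torus whose mean curvature sphere at $x$ is $P'$. These tori press $P$ from both sides, so $P$ is held. This proves the claim.

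The mean curvature spheres of the minimal Clifford torus at $(1,1)/\sqrt2$ and at $e^{i\theta}(1,1)/\sqrt2$ are great spheres meeting at the angle $\theta$. All pairs of spheres meeting at a given angle in $(0,\pi)$ are M\"obius equivalent. Hence any two spheres that meet transversally are mean curvature spheres of one torus, and if one of them is held, so is the other. Any sphere and $B_0$ both meet a third sphere transversally. So all spheres are held, and then so are all tori.
\end{proof}

Write $t_\pm=\max(\pm t,0)$ for real $t$. For a normal field $u$ on the bodies $B$ of a cage with contacts $e$, we have
\begin{equation}\label{cage}
\sum_B\|u\|^2_{H^2(B)}\le C\Big(\sum_BQ_B(u)+\sum_e(\ell_eu)_-^2\Big).
\end{equation}
For an anchor this follows from Lemma \ref{lock}, since $Q_B$ controls $u$ modulo Jacobi fields. For any other root, \eqref{span} gives in the same way
$$
\|u\|^2_{H^2(B)}\le C\Big(Q_B(u)+\sum_i\langle u(x_i),\nn_i\rangle_+^2\Big).
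$$
If $B_i$ is the root pressing at $x_i$, through the contact $e$, then $\langle u(x_i),\nn_i\rangle_+\le(\ell_eu)_-+C\|u\|_{H^2(B_i)}$. So \eqref{cage} follows by induction.

Finally, a compact family of pointed tori is covered by finitely many compact neighborhoods, over each of which a single cage deforms continuously. We therefore have

\begin{lemma}\label{uniform}
Suppose that $(B,y)$ ranges over a compact family of pointed tori. Then $B$ is the root of a cage with the following properties, uniformly in $(B,y)$. The number of bodies and contacts is bounded, and they range over compact families. On each body the contact points, including $y$ and the symmetric images of the contact points on anchors, are separated by a positive constant. The constant in \eqref{cage} is bounded.
\end{lemma}

\section{Closed Willmore surfaces}\label{closed}

In this section we prove Theorem \ref{main} and derive its consequences. We may assume that $\Sigma$ itself is not Willmore. Let $\LL$ be the linearization of $\WW$ at $0$, and put $Q(u,v)=\int v\,\LL u$ and $Q(v)=Q(v,v)$. The operator $\LL$ is symmetric, with leading part $\frac12\Delta^2$.

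\subsection{The Willmore part of the surface}

No contact may be placed near $K$, although the surface may be unstable there. We deal with this by reversing the sign of $Q$ in finitely many directions.

\begin{lemma}\label{free}
There is a smoothly bounded open set $U\supset K$, with $\HH=0$ near $\overline U$, and a finite dimensional space $\mathcal Z\subset C_c^\infty(U)$ on which $Q$ is negative definite, with the following property. Let $\Pi$ be the $Q$-orthogonal projection onto $\mathcal Z$, and put $\Omega=\Sigma\setminus\overline U$ and $Q^\sharp(v)=Q(v,v-2\Pi v)$. Then for some constant $M$
\begin{equation}\label{sharp}
Q^\sharp(v)+M\|v\|^2_{L^2(\Omega)}\ge c\|v\|^2_{H^2(\Sigma)} .
\end{equation}
\end{lemma}

\begin{proof}
If $K$ is empty, take $U$ empty and use G\r{a}rding's inequality. Otherwise enlarge a small smoothly bounded neighborhood of $K$ by collars, to get an increasing family $U_s$ inside the region where $\HH=0$. The index of $Q$ on $H^2_0(U_s)$ is finite and nondecreasing. So it takes the same value at some $s<s'$. Let $U=U_s$, and let $\mathcal Z\subset C_c^\infty(U)$ be a negative definite subspace of that dimension. Then $Q\ge0$ on the $Q$-orthogonal complement $\mathcal Z^\perp$ in $H_0^2(U_{s'})$.

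Suppose that $v\in H^2_0(U)\cap\mathcal Z^\perp$ and $Q(v)=0$. Then $v$ is $Q$-orthogonal to both $\mathcal Z^\perp$ and $\mathcal Z$, so $\LL v=0$ on $U_{s'}$. Solutions of analytic elliptic equations are analytic \cite{morrey}; this applies first to the Willmore surface $U_{s'}$ and then to $v$. Since $v$ vanishes on a collar in each component, $v=0$. Therefore $Q^\sharp(v)=Q(v-\Pi v)-Q(\Pi v)$ is positive definite on $H^2_0(U)$.

If \eqref{sharp} failed, there would be $v_j$ of unit $H^2$ norm with $Q^\sharp(v_j)+j\|v_j\|^2_{L^2(\Omega)}\le1/j$. A weak limit $v$ lies in $H^2_0(U)$ and has $Q^\sharp(v)\le0$, so it is zero. Then $v_j\to0$ in $L^2$, which contradicts G\r{a}rding's inequality since $Q^\sharp\ge Q$.
\end{proof}

\subsection{The configuration}

Fix a large constant $R$. Choose a maximal $R\ep$-separated set among the points of $\Omega$ at distance at least $R\ep$ from $U$, and a unit normal at each of its points. Give each point a partner at distance $R\ep/3$, with the normal pointing to the opposite side. We call all these points \emph{pins}. The $\ep$-discs about the pins have total area at most $C(\Sigma)R^{-2}$. We fix $R\ge30$ so that this is less than $\delta$. From now on constants may depend on $R$.

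At a pin with normal $\nn$, place a small torus of revolution of fixed size, similar to $T$ in the stereographic chart centered there. Let it lie on the side $\nn$ and touch $\Sigma$ at a point of its outer equator. Its principal curvatures there are a large multiple of $(1,\sqrt2-1)$, so it presses $\Sigma$ from the side $\nn$. These pointed tori and contacts lie in compact families independent of $\ep$. Attach to each torus its own cage from Lemma \ref{uniform}.

The anchors involve finitely many elements $\tau,g_1,g_2$ of $\mathbb G$. Perturb them into a finite subgroup $\Gamma\supset\Gamma_0$, so slightly that the contacts become approximate contacts. Let $B$ run over $\Sigma$ and the bodies of all the cages. Let $\Gamma_B$ be the symmetry group if $B$ is an anchor, and the trivial group otherwise. Form the closed surface
$$
S=\bigsqcup_B\ \Gamma\times_{\Gamma_B}B,\qquad\text{immersed by }[g,x]\mapsto gx .
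$$
Its contacts are the $\Gamma$-translates of those above. In particular, an anchor $\tau(sT)$ contributes the pairs $[g,\tau x_i]$, $[g\tau g_i\tau^{-1},\tau x'_i]$. By Lemma \ref{lock}(1) and Lemma \ref{first}, $\Gamma$ acts freely on the contact points, and each of them belongs to exactly one contact. On each component they are at least $10\ep$ apart.

We consider only $\Gamma$-invariant fields $u$ and $\Gamma$-invariant families $(\mu_e)$. We define $d_e$ and $F_e$ for one contact in each orbit and extend them by symmetry. All integrals over $S$ and sums over contacts are divided by $|\Gamma|$. This amounts to working on one copy of $\Sigma$ and of each cage, with weight $\frac14$ on the anchors. Thus no constant depends on $\Gamma$. The inequality \eqref{cage} is unaffected by the perturbation, which only moves anchors by isometries.

Let $f=\WW(0)$, which vanishes on $U$ and on the bodies. Since $W(S_u)$ is the integral of a smooth function of the 2-jet of $u$, \eqref{small} implies
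\begin{equation}\label{taylor}
\Big|\int\varphi\,(\WW(u)-f-\LL u)\Big|\le C\kappa\int|u|_2|\varphi|_2 ,
\end{equation}
where $|\cdot|_j$ is the pointwise norm of the $j$-jet. Put $\Pi=0$ on the bodies, and define
$$
E(v)=\|v\|^2_{H^2(S)}+\ep^{-2}\|v\|^2_{L^2(\Omega)} .
$$
By interpolation,
\begin{equation}\label{interp}
\|v\|^2_{L^2(\Omega)}\le\ep^2E(v),\qquad\|v\|^2_{H^1(\Omega)}\le C\ep E(v).
\end{equation}
Fix a smooth function $\vartheta\ge0$ on $\Sigma$ that equals $1$ on $\Omega$ and vanishes on the supports of the elements of $\mathcal Z$. Put $\Theta=\ep^{-2}\vartheta$ on $\Sigma$ and $\Theta=1$ on the bodies.

\begin{lemma}\label{coercive}
Suppose that $c_0>0$ is fixed and that $\ep$ is small. Then for all $t\in[0,1]$
$$
Q^\sharp(v)+(1-t)\int\Theta v^2+c_0t\sum_e(\ell_ev)_-^2\ge cE(v).
$$
\end{lemma}

\begin{proof}
Let $P(v)=Q^\sharp(v)+M\|v\|^2_{L^2(\Omega)}$. By \eqref{sharp}, $P(v)$ is at least $c\|v\|^2_{H^2(\Sigma)}$ plus the sum of the $Q_B(v)$ over the bodies. Clearly $E(v)\le C(P(v)+\int\Theta v^2)$.

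By \eqref{cage}, the quantity $P(v)+\sum(\ell_ev)_-^2$ controls $\|v\|^2_{H^2(S)}$. It therefore controls the sum of $\langle v,\nn\rangle_+^2$ over the pins. Every point of $\Omega$ lies within $C\ep$ of two partner pins, whose normals point to opposite sides. So $|v|$ at that point is bounded by the two values of $\langle v,\nn\rangle_+$ and the local oscillation of $v$. The Sobolev inequality at scale $\ep$ gives
$$
\ep^{-2}\|v\|_{L^2(\Omega)}^2\le C\sum_{\rm pins}\langle v,\nn\rangle_+^2+C\|v\|^2_{H^1(\Omega)}+C\ep^2\|v\|^2_{H^2(\Omega)} .
$$
The last two terms are $o(1)E(v)$ by \eqref{interp}. Hence also $E(v)\le C(P(v)+\sum(\ell_ev)_-^2)$. Take a convex combination of the two bounds, and note that $P(v)-Q^\sharp(v)\le M\ep^2E(v)$.
\end{proof}

\subsection{The a priori estimate}

Let $0<\mu_0\le\ep^3$, and let $[\,\cdot\,]$ denote the nearest point projection of $\R$ onto $[\mu_0,\ep]$. For $t\in[0,1]$ we consider the system
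\begin{equation}\label{system}
\left\{\aligned
t\,\WW(u)+(1-t)(\LL+\Theta)u&=t\sum_eF_e(u,\mu_e),\\
\mu_e&=[\,\mu_e-d_e(u,\mu_e)\,].
\endaligned\right.
\end{equation}
The first equation is pointwise on $S$, and its sum runs over all contacts without normalization. The second says that $\mu_e=\mu_0$ if $d_e>0$, and that $\mu_e=\ep$ if $d_e<0$.

\begin{proposition}\label{apriori}
Suppose that $\ep$ is small and that $(u,\mu)$ solves \eqref{system}, with $u$ satisfying \eqref{small}. Then, uniformly in $t$ and $\mu_0$,
$$
|u|\le C\ep^{9/8},\qquad t\mu_e\le C\ep^{9/8},\qquad|\nabla^ju|\le C\kappa^2\ep^{2-j}\quad(1\le j\le6).
$$
\end{proposition}

\begin{proof}
We localize the energy with a weight. Fix $x_0\in\Sigma$ and let $\eta=\ep^{1/4}$. Mollify $(\operatorname{dist}(\cdot,U\cup\{x_0\})-\eta)_+$ at scale $\eta/2$ to get a function $h$, and put $\chi=e^{-h/\eta}$. Then $\chi=1$ within distance $\eta/2$ of $U\cup\{x_0\}$, and $|\nabla^j\chi|\le C\eta^{-j}\chi$ for $j=1,2$. On each cage let $\chi$ be the constant equal to its value at the pin. Then $\chi$ takes the same value $\chi_e$ at both points of a contact, and
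\begin{equation}\label{weight}
\int_\Omega\chi^2\le C\eta,\qquad\sum_e\chi_e^2\le C\ep^{-2}\eta .
\end{equation}
Let $v=\chi u$ and $E=E(v)$. We pair the first equation of \eqref{system} with
$$
\varphi=\chi^2u-2\Pi u .
$$
Note that $\Pi u=\Pi v$, and that this field vanishes wherever $f$, $\Theta$ or some $F_e$ is nonzero.

\emph{The left side.} The derivatives of $\chi$ vanish outside $\Omega$. Commuting them past $u$ produces terms bounded by $\eta^{-1}|v|_1+\eta^{-2}|v|$, and by \eqref{interp} this has norm $o(1)\sqrt E$ in $L^2(\Omega)$. Hence $Q(u,\varphi)=Q^\sharp(v)+o(1)E$, and the error in \eqref{taylor} is $O(\kappa)E$. Moreover $|\int f\varphi|\le C\ep\sqrt{\eta E}$ by \eqref{weight}. So the left side is at least
\begin{equation}\label{left}
Q^\sharp(v)+(1-t)\int\Theta v^2-o(1)E-C\ep\sqrt{\eta E}.
\end{equation}

\emph{The right side.} Each contact $e$ has at least one of its points on a body $B$, where the contact points are uniformly separated. Pair the equation with a bump function of fixed size on $B$ that equals $1$ near this point and vanishes near the others. Since $f=0$ on $B$, \eqref{taylor} and Proposition \ref{contact}(2) give
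\begin{equation}\label{mubound}
t\mu_e\le C\|u\|_{H^2(B)},\qquad\text{hence}\qquad\sum_e(t\chi_e\mu_e)^2\le CE .
\end{equation}
Put $|v|_e=|v(e_+)|+|v(e_-)|$. The Sobolev inequality, at scale $\ep$ on $\Omega$ and at unit scale on the bodies, gives $\sum|v|_e^2\le CE$. On the $\ep$-discs about $e_\pm$ we have $\chi=\chi_e(1+o(1))$ and $u=u(e_\pm)+O(\ep^2)$. So by Proposition \ref{contact}
$$
\int F_e\varphi=\chi_e^2\mu_ed_e+\chi_e\mu_e\big(o(1)|v|_e+O(\chi_e\ep^2)\big).
$$
Since $|d_e|\le C\ep$, the second equation of \eqref{system} yields
$$
\mu_ed_e\le C\ep^4-c(d_e)_-^2\le C\ep^4-c_0(\ell_eu)_-^2
$$
for a fixed $c_0>0$. We sum over $e$ and use \eqref{weight}, \eqref{mubound} and the Cauchy--Schwarz inequality. The right side is then at most
\begin{equation}\label{right}
-c_0t\sum_e(\ell_ev)_-^2+o(1)E+C\ep\sqrt{\eta E}+C\ep^2\eta .
\end{equation}

By \eqref{left}, \eqref{right} and Lemma \ref{coercive} we conclude that
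$$
E\le C\ep^2\eta=C\ep^{9/4}.
$$
Now $v=u$ near $x_0$, and also on the whole cage at $x_0$ if $x_0$ is a pin. Since $x_0$ is arbitrary, the bounds on $|u|$ and $t\mu_e$ follow. The embedding $H^2\subset C^{0,39/40}$ also shows that the oscillation of $u$ on any $\ep$-disc in $S$ is at most $C\ep^{9/8+39/40}=C\kappa^2\ep^2$.

\emph{Higher derivatives.} The Willmore operator has the form
\begin{equation}\label{quasi}
\WW(u)=a_4(u,\nabla u)\nabla^4u+a_3(u,\nabla u,\nabla^2u)\nabla^3u+a_2(u,\nabla u,\nabla^2u),
\end{equation}
with smooth coefficients that also depend on the point. In normal coordinates about any point, put $\tilde u(x)=\ep^{-2}(u(\ep x)-u(0))$, and multiply \eqref{system} by $\ep^2$. By \eqref{small} and Proposition \ref{contact}(2), the fourth order coefficients are uniformly elliptic and bounded in $C^3(D)$, and all other terms are $O(\ep)$ in $C^3(D)$. The interior Schauder estimate gives
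$$
\|\tilde u\|_{C^{6,\alpha}(\frac12D)}\le C(\kappa^2+\ep)\le C\kappa^2 . \qedhere
$$
\end{proof}

\subsection{The approximation theorems}

We now have all that is needed to prove the main results.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a small $\ep$. Let $\mathcal O$ be the open set of $\Gamma$-invariant $C^6$ fields that satisfy \eqref{small} strictly, and let $n$ be the number of orbits of contacts. Extend $d_e$ and $F_e$ to all real $\mu_e$ by evaluating them at $[\mu_e]$.

In view of \eqref{quasi}, the first equation of \eqref{system} can be written as
$$
\big((t\,a_4(u,\nabla u)+(1-t)a_4(0,0))\nabla^4+\lambda\big)u=\mathcal R(t,u,\mu),
$$
where $\mathcal R$ is continuous and bounded with values in $C^{2,\alpha}$. For a large constant $\lambda$, the linear operator on the left is invertible from $C^{6,\alpha}$ to $C^{2,\alpha}$, uniformly in $t$ and $u\in\overline{\mathcal O}$. Inverting it turns \eqref{system} into the fixed point equation of a compact homotopy on $\overline{\mathcal O}\times[-1,1]^n$. By Proposition \ref{apriori} there is no fixed point on the boundary.

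At $t=0$ the first equation is $(\LL+\Theta)u=0$. Pairing it with $u-2\Pi u$ and using Lemma \ref{coercive}, we see that $u=0$ is its only solution. The $\mu$-component of the map takes values in $[\mu_0,\ep]^n$, so it can be scaled to zero without creating fixed points on the boundary. Hence the Leray--Schauder degree is $\pm1$, and \eqref{system} has a solution at $t=1$.

This solution has $\mu_e\le C\ep^{9/8}<\ep$. So for each contact either $d_e=0$ or $\mu_e=\mu_0$. Now let $\mu_0\to0$ with $\ep$ fixed. A subsequence of the solutions converges in $C^6\times\R^n$. If $\mu_e\to0$, then $F_e\to0$, and the limit $S_u$ is Willmore near $e_\pm$. At every other contact the limit has $d_e=0$ and $\WW(u)=F_e$, and we insert the annulus of Proposition \ref{contact}(3). The result is a closed immersed Willmore surface, which is smooth by elliptic regularity. Let $\Sigma'$ be $\Sigma$ with the $\ep$-discs about the pins removed, and let $\textup{M}^2$ be the component containing $\Sigma'$.

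By \eqref{small}, $\|u\|_{C^2(\Sigma)}\to0$ as $\ep\to0$. On $U$ the surface $S_u$ is Willmore. Its mean curvature is bounded and solves $\Delta H=-|\IIo|^2H$, with bounded right side and with a metric bounded in $C^1$. So $H$ is locally bounded in $C^{1,\alpha}$, and then $u$ is locally bounded in $C^{3,\alpha}$. Iterating, $u$ is bounded near $K$ in every $C^j$, independently of $\ep$. By interpolation $u\to0$ in $C^\infty$ on a fixed neighborhood of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{runge}]
Choose a compact subsurface $N_0$ with $K$ in its interior. Near each boundary curve, a collar coordinate $s$ and a normal coordinate $z$ give an immersion of $\Sp^1\times(-c,c)^2$ into $\Sp^3$, in which $N_0$ appears as $\{s\le0,\ z=0\}$. In the $(s,z)$-plane take an immersed arc that arrives along the negative $s$-axis, makes a loop, and returns along the same axis. Its product with $\Sp^1$ joins $N_0$ to a second copy of $N_0$. Thus $\hat x|_{N_0}$ extends to an immersion of the double of $N_0$. We connect the components by immersed tubes attached to the second copy. Now apply Theorem \ref{main} to a compact neighborhood of $K$ in the interior of $N_0$, with $\delta=1/j$ and $l=j$.

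If $\textup{N}^2$ is orientable and $\textup{M}^2_j$ is not, we lift $\iota_j$ to the orientation cover.
\end{proof}

\subsection{Scalar invariants of closed Willmore surfaces}

We finish by returning to local invariants. Each scalar invariant, such as those constructed in \cite{QWZ}, is a continuous function of a finite jet of the surface wherever it is defined. So Theorem \ref{runge} immediately gives

\begin{corollary}
Suppose that a closed condition on the jets of a surface, at one point or at finitely many points, holds on all closed connected Willmore surfaces in $\Sp^3$. Then it holds on all connected Willmore surfaces. In particular this applies to any identity or non-strict inequality among local scalar conformal invariants.
\end{corollary}

For the same reason, on any compact piece free of umbilical points, the conformal Gauss map and the minimal associate surfaces in $\mathbb H^4$ and $\R^{1,4}$ of a Willmore surface (cf. \cite{QWZ}) are locally smooth limits of those of closed Willmore surfaces.

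\begin{appendix}

\section{The linear problem on the catenoid}\label{app}

Here we prove Lemma \ref{linear}. Put $J_0=r^2J$. We solve $J_0\psi=r^2g$ and then $J_0\phi=r^2\psi$, separating the Fourier modes $e^{ij\theta}$. We normalize so that $\|g\|_*+\|\beta\|\le1$. Then $|r^2g|\le(r^2+a)\|g\|_*\le2r$. It suffices to bound the $L^2(d\theta)$ norms of $\psi$ by $C$ and of $\phi$ by $Cr^2$, since Schauder estimates on unit bands then bound $\|\phi\|$.

\emph{The modes $|j|\ge2$.} On these modes $-J_0$ is positive, and we solve both equations with the Dirichlet data prescribed by $\beta$. The $L^2(d\theta)$ norm of a solution is a subsolution, with the norm of the source on the right, for the operator
$$
\mathcal P=\partial_t^2-(4-2\sech^2t),
$$
which obeys the maximum principle. One calculates
$$
\mathcal Pr\le-r,\qquad\mathcal Pr^2=0,\qquad\mathcal Pr^3=(5-4\sech^2t)r^3\ge r^3 .
$$
The barrier $Cr$ bounds $\psi$. The barrier $C(2r^2-r^3)$ then bounds $\phi$.

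\emph{The modes $|j|\le1$.} The kernel of $J_0$ is spanned by $\tanh t$ and $t\tanh t-1$ for $j=0$, and by $\sech t$ and $\sinh t+t\sech t$ for $|j|=1$. By variation of constants, the solution of $J_0y=h$ with zero Cauchy data at $t=0$ satisfies
\begin{equation}\label{duhamel}
|y(t)|+|y'(t)|\le Cr(t)\,\Big|\int_0^t\frac{|h(s)|}{r(s)}\,ds\Big| .
\end{equation}
Let $\psi_g$ be this solution for the low modes of $r^2g$. Then $|\psi_g|+|\psi_g'|\le Cr\|g\|_*$. As the low part of $\psi$ we take
$$
\psi_g+\gamma_0\tanh t+\frac\gamma L(t\tanh t-1)+a(\sinh t+t\sech t)\langle\gamma_1,e^{i\theta}\rangle .
$$
We choose $\gamma_0,\gamma\in\R$ so that $\pm\psi(\pm L,\cdot)$ has the same mean as $\Delta y_\pm$ on $\partial D$. We choose $\gamma_1\in\R^2$ so that $\psi(L,\cdot)-\psi(-L,\cdot)$ has the same first harmonic as $\Delta(y_++y_-)$. These coefficients are bounded, and
$$
\gamma=\tfrac12\Delta(y_+-y_-)(0)+O(\|g\|_*)+O(\|\beta\|/L).
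$$
This gives (3). The low part of $\phi$ is the solution with zero Cauchy data at $t=0$. As $\psi$ is bounded, \eqref{duhamel} gives $|\phi|\le Cr^2$. This defines $\GG$ and proves the first bound in (1).

By construction, $\bb_L\phi-\beta$ consists of the boundary data of a pair of the form $c'_\pm+\langle b_\pm,x\rangle\pm|x|^2\langle b,x\rangle$. The map $\DD$ is injective on such pairs, which proves (2).

It remains to estimate $\DD\bb_L\phi$. The high modes do not contribute, and $\psi_g$ contributes $O(\|g\|_*)$. For the other three terms we let $L\to\infty$, after translating either end of the cylinder to a fixed position. The equation becomes $\Delta\phi=\psi$ on the punctured disc, with $\psi=\gamma\pm\gamma_0\pm\langle\gamma_1,x\rangle$. In the modes $|j|\le1$ it has only one solution with $|\phi|\le Cr^2$. Hence the contribution of these terms to $\bb_L\phi$ differs by $o(1)(|\gamma_0|+|\gamma|+|\gamma_1|)$ from the boundary data of the pair
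$$
\tfrac14(\gamma_0\pm\gamma)|x|^2+\tfrac18|x|^2\langle\gamma_1,x\rangle .
$$
These data are annihilated by $\DD$, which proves the second bound in (1).

\end{appendix}

\end{document}
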